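\documentclass[12pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsfonts,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{out}{Outline}

\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\title[$L^2$-homology of Poincar\'e pairs]{On the $L^2$-homology of Poincar\'e pairs}
\author{Claude}
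\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a residually torsion-free nilpotent group of finite cohomological dimension. We show that a Poincar\'e pair of dimension less than $2j$, aspherical or not, carries no nonzero mod $2$ $L^2$-homology class of $G$ of degree $j$. In dimension $2j$, such a class always has nonzero self-intersection. We also prove two large-scale theorems. If $G$ has a finite classifying space and $b_j^{(2)}(G)\neq 0$, then $G$ does not coarsely embed in any Poincar\'e duality group of dimension less than $2j$, and every continuous map from $EG$ to a manifold of dimension less than $2j$ has fibers of arbitrarily large diameter. One application is the action dimension conjecture of Davis and Okun for all cubulated hyperbolic groups and all finitely generated Coxeter groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
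\tableofcontents

\section{Introduction}

Since the work of Browder, Spivak and Wall, a recurring question has been how much of the topology of manifolds is forced by Poincar\'e duality. One part of the question concerns the fundamental group: what does the dimension of a Poincar\'e space tell us about its group? The best known prediction is the Singer conjecture, according to which the $L^2$-Betti numbers of a closed aspherical $n$-manifold vanish in degrees $j>n/2$ \cite[ch.~11]{Luck}. Davis and Okun \cite{DO} proposed that the same vanishing holds for every group acting properly on a contractible $n$-manifold. This is the \emph{action dimension conjecture}.

Choi \cite{Choi} recently proved the Singer conjecture for finite aspherical Poincar\'e complexes whose fundamental groups virtually embed in right-angled Artin groups. His proof combines a vanishing theorem for Tor with Steenrod's cup-$i$ products. In this paper we show that the bound $n/2$ is a much more general phenomenon. It persists without asphericity, for pairs with arbitrary boundary, and even when there is no group action on the $n$-dimensional space at all.

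Klein, Qin and Su \cite[thm.~A]{KQS} showed that the duality isomorphisms for a pair $(X,Y)$ do not force $Y$ to be a Poincar\'e space. We shall use only the weaker of the resulting notions, and only modulo $2$. Throughout, $k$ is the field with two elements.

\begin{definition}\label{def_pair}
A CW pair $(X,Y)$ is a \emph{duality pair} of formal dimension $n$ if there is a class $[X]\in H_n(X,Y;k)$ such that
\begin{equation}\label{eq_duality}
[X]\cap\colon H^m(X,Y;M)\longrightarrow H_{n-m}(X;M)
\end{equation}
is an isomorphism for all $m$ and all local systems $M$ of $k$-vector spaces on $X$. The pair is \emph{aspherical} if $X$ is connected and aspherical.
\end{definition}

Every Poincar\'e CW pair in the sense of \cite{Wall} or \cite[def.~1.1]{KQS} is a duality pair. No finite domination is assumed, and $Y$ may be empty.

Our groups will be residually torsion-free nilpotent, which we abbreviate to RTFN. The group algebra $kG$ of such a group lies in a canonical division ring $\D$, which has an involution $a\mapsto\bar a$ extending $g\mapsto g^{-1}$ (see Section \ref{sec_prelim}). The \emph{mod $2$ $L^2$-homology} of $G$ is the right $\D$-vector space $H_*(G;\D)$. If $G$ has a finite classifying space, then
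\begin{equation}\label{eq_compare}
b_j^{(2)}(G)\le \dim_{\D}H_j(G;\D),
\end{equation}
where the left side is the usual $L^2$-Betti number; see \cite[\S2]{AOS} and \cite[\S4]{Choi}.

In the next three theorems, $G$ is an RTFN group of finite cohomological dimension.

\begin{bigthm}[Vanishing]\label{thm_vanishing}
Let $(X,Y)$ be a duality pair of formal dimension $n$, and let $f\colon X\to BG$ be any map. Then
\[
f_*\colon H_j(X;\D)\longrightarrow H_j(G;\D)
\]
is zero whenever $2j>n$.
\end{bigthm}

\begin{remark}\label{rem_sharp}
The bound is sharp for every nonzero class. Indeed, a class of degree $j$ is carried by a finite $j$-complex. Such a complex has a thickening to a compact $2j$-manifold, obtained from an immersion in $\mathbb R^{2j}$. Note also that the source of $f_*$ need not vanish. For example, $H_2(X;\D)\ne0$ if $X$ is the connected sum of two copies of $S^1\times S^2$ and $G=\pi_1(X)$.
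\end{remark}

When $n=2j$, the space $H_j(X;\D)$ has a hermitian intersection form $\lambda$ with values in $\D$. Set
\[
\Sym(\D)=\{a\in\D : \bar a=a\},\qquad \Alt(\D)=\{a+\bar a : a\in\D\}.
\]

\begin{bigthm}[Anisotropy]\label{thm_anisotropy}
Let $(X,Y)$ be a duality pair of formal dimension $2j$, and let $f\colon X\to BG$ be any map. If $x\in H_j(X;\D)$ and $f_*x\neq0$, then $\lambda(x,x)\notin\Alt(\D)$. In particular, if $f$ is a homotopy equivalence, then $\lambda(x,x)\ne0$ for all $x\neq0$.
\end{bigthm}

The quotient $\Sym(\D)/\Alt(\D)$ is a right $\D$-vector space under $s\cdot a=\bar asa$. It turns out to consist of exactly the $L^2$-homology of $G$, with all degrees taken together.

\begin{bigthm}[Symmetric Elements]\label{thm_symmetric}
The vector space $\Sym(\D)/\Alt(\D)$ has a finite filtration whose $j$-th quotient is $H_j(G;\D)$. Hence
\[
\dim_{\D}\Sym(\D)/\Alt(\D)=\sum_j\dim_{\D}H_j(G;\D).
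\]
\end{bigthm}

Our other results belong to large-scale geometry. Call a group \emph{admissible} if it has a subgroup of finite index which is RTFN and has a finite classifying space. Right-angled Artin groups are RTFN \cite{DK}. Therefore virtually compact special groups \cite{HW1}, cubulated hyperbolic groups \cite{Agol} and finitely generated Coxeter groups \cite{HW2} are admissible.

\begin{bigthm}[Coarse Embedding]\label{thm_coarse}
Let $(X,Y)$ be an aspherical duality pair of formal dimension $n$. Suppose that a group $G$ coarsely embeds in $\pi_1(X)$, and let $2j>n$.
\begin{enumerate}
\item If $G$ is RTFN, then $H_j(G;\D)=0$.
\item If $G$ is admissible, then $b_j^{(2)}(G)=0$.
\end{enumerate}
\end{bigthm}

There is no residual hypothesis on $\pi_1(X)$ here. It may be any Poincar\'e duality group.

\begin{bigthm}[Large Fibers]\label{thm_fibers}
Suppose an admissible group $G$ acts simplicially, properly and cocompactly on a contractible simplicial complex $E$, and $b_j^{(2)}(G)\neq0$. Let $W$ be any topological manifold of dimension less than $2j$. Then for every continuous map $f\colon E\to W$ and every $R>0$, there are points $x,y\in E$ with
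\[
f(x)=f(y)\qquad\text{and}\qquad \operatorname{dist}(x,y)>R.
\]
\end{bigthm}

Distances are measured in the standard path metric. No equivariance, properness or uniformity is required of $f$. Recall from \cite{BKK} that the \emph{action dimension} of a group is the least dimension of a contractible manifold on which it acts properly discontinuously.

\begin{bigcor}[Action Dimension Conjecture]\label{cor_action}
If $G$ is admissible and $b_j^{(2)}(G)\neq0$, then the action dimension of $G$ is at least $2j$. Equality holds if $G$ has a finite $j$-dimensional classifying space.
\end{bigcor}

For example, let $K$ be a finite aspherical $2$-complex with $\chi(K)>0$ whose fundamental group is infinite, hyperbolic and cubulated. Then every map from the universal cover of $K$ to a $3$-manifold has arbitrarily large fibers, and $\pi_1(K)$ has action dimension $4$.

The large-scale theorems depend on the following algebraic result. Choi's Tor theorem \cite[thm.~3.5]{Choi} is the case in which $N$ is the trivial module and $G$ lies in a right-angled Artin group.

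\begin{bigthm}[Flatness]\label{thm_flat}
Let $G$ be any RTFN group. Then $\D\otimes_k\D$, with the diagonal action, is a flat $kG$-module. That is,
\[
H_i(G;N\otimes_k\D\otimes_k\D)=0
\]
for all $i>0$ and all $kG$-modules $N$.
\end{bigthm}

\begin{remark}
We do not settle the Singer conjecture or the action dimension conjecture for arbitrary groups. Moreover, Theorems \ref{thm_vanishing}--\ref{thm_symmetric} are statements in characteristic $2$ only. The analogue of Theorem \ref{thm_vanishing} fails at every odd prime, already for closed aspherical manifolds \cite{AOS21}.
\end{remark}

\begin{out}
Section \ref{sec_prelim} describes the division ring $\D$ and the Tate complex of an involution. Theorem \ref{thm_flat} is proved in Section \ref{sec_flat}. Section \ref{sec_squares} develops the vanishing criterion on which the remaining results are based. Theorems \ref{thm_vanishing}, \ref{thm_anisotropy} and \ref{thm_symmetric} are proved in Section \ref{sec_duality}, and Theorem \ref{thm_coarse} in Section \ref{sec_coarse}. Section \ref{sec_fibers} contains the proofs of Theorem \ref{thm_fibers} and Corollary \ref{cor_action}. In Section \ref{sec_history} we discuss the origins of the methods.
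\end{out}

\section{Preliminaries}\label{sec_prelim}

Modules are left modules. Tensor products are taken over $k$ and carry the diagonal action. We write $P_\bullet$ for the homogeneous bar resolution of $k$ over $kG$, and $C_\bullet(G;M)=(P_\bullet\otimes M)_G$. This complex is an exact functor of $M$. A map $X\to BG$ induces a chain map $C_\bullet(X;M)\to C_\bullet(G;M)$ which is natural in $M$. We say that $G$ is \emph{finite dimensional} if the functor $H_m(G;-)$ vanishes on $kG$-modules for all large $m$.

\subsection{The division ring}
Let $G$ be RTFN, and let $G=G_1\supseteq G_2\supseteq\cdots$ be its rational lower central series. Each $G/G_m$ is torsion-free nilpotent, $G_m/G_{m+1}$ is central in $G/G_{m+1}$, and $\bigcap_mG_m=1$. Order each abelian group $G_m/G_{m+1}$, and order $G$ lexicographically. This order is bi-invariant, and the subgroups $G_m$ are convex.

Let $L$ be the ring of formal series over $G$ with coefficients in $k$ and well-ordered support. It is a division ring by the theorem of Malcev and Neumann \cite{Neumann}. For a subgroup $H$, let $\D_H$ be the smallest division subring of $L$ containing $kH$, and set $\D=\D_G$. The group $G$ acts on $\D$ by left multiplication.

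Series supported on distinct cosets of $H$ are independent. So $\D$ is Hughes-free, and by \cite{Hughes} it is the division ring used in \cite{AOS} and \cite{Choi}. We need two facts from \cite[lems.~3.1 and 4.1]{Choi}. First, $g\mapsto g^{-1}$ extends to an anti-automorphism $a\mapsto\bar a$ of $\D$ whose square is the identity. Second, multiplication $\D\otimes_{kG}\D\to\D$ is bijective. Consequently there is an isomorphism
\begin{equation}\label{eq_coinvariants}
(\D\otimes\D)_G\overset{\cong}{\longrightarrow}\D,\qquad a\otimes b\mapsto\bar ab,
\end{equation}
which takes the interchange of factors to the involution.

Let $V$ be the algebra of all functions $G\to k$, with the action $(hv)(g)=v(h^{-1}g)$.

\begin{lemma}\label{lem_split}
The map $\D\to V\otimes\D$ given by $a\mapsto1\otimes a$ is a split injection of $kG$-modules.
\end{lemma}

\begin{proof}
Regard the elements of $L$ as functions on $G$. A subset of a well-ordered set is well-ordered, so the pointwise product defines a $kG$-linear map $V\otimes\D\to L$. It sends $1\otimes a$ to $a$. Compose it with a retraction $L\to\D$ of left $\D$-vector spaces.
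\end{proof}

\subsection{Tate complexes}
Let $C$ be a non-negatively graded chain complex over $k$ with an involution $\tau$. Give the direct sum $\bigoplus_mC_m$ the ungraded differential
\[
d=\partial+1+\tau .
\]
We call its cycles and boundaries \emph{Tate cycles} and \emph{Tate boundaries}, and we write $\widehat H(C)$ for its homology. Thus a Tate cycle is a finite sum $c=\sum c_m$ with $\partial c_{m+1}=(1+\tau)c_m$ for all $m$. We say that $c$ has \emph{degree $\le j$} if $c_m=0$ for $m>j$. For a vector space $T$ with involution, placed in a single degree, $\widehat H(T)=\ker(1+\tau)/\im(1+\tau)$.

A short exact sequence of complexes with involution gives an exact triangle on $\widehat H$.

\begin{lemma}\label{lem_tate}
We have $\widehat H(C)=0$ in each of the following cases.
\begin{enumerate}
\item Every $C_m$ is free over $k[\tau]$.
\item The complex $C$ is bounded and acyclic.
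\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be a nonzero Tate cycle. In case (1), its highest component is invariant, so equals $(1+\tau)b$ for some $b$. Then $c+db$ has lower degree. In case (2), its lowest component is a cycle, so equals $\partial b$ for some $b$. Then $c+db$ begins in a higher degree. Either process terminates.
\end{proof}

\section{Flatness}\label{sec_flat}

The goal of this section is to prove Theorem \ref{thm_flat}. We expand a cycle as a series over a nilpotent quotient of $G$, and then clear denominators.

Every $a\in L$ can be written as $a=\sum_qa_q$, where $q$ runs over $G/G_m$ and $a_q$ is the part of $a$ supported on the coset $q$. The set of $q$ with $a_q\neq0$ is well-ordered. Let $L_m\subseteq L$ be the subring of those $a$ for which every $a_q$ has finite support. Clearly $L_m\subseteq L_{m+1}$.

\begin{lemma}\label{lem_union}
We have $\D\subseteq\bigcup_mL_m$.
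\end{lemma}

\begin{proof}
It suffices to show that the union is a division ring. Let $0\neq a\in L_m$, and let $g$ be the least element of its support. The support meets $gG_m$ in a finite set. After increasing $m$, we may assume that this set is $\{g\}$. Then $a=g(1+u)$, where $u\in L_m$ is supported on positive elements of $G/G_m$. By Neumann's lemma \cite{Neumann} for the ordered group $G/G_m$, the series $\sum_iu^i$ is supported on a well-ordered set of cosets, and only finitely many of its terms contribute to each coset. Hence $a^{-1}\in L_m$.
\end{proof}

Fix $m$, put $Q=G/G_m$, and let
\[
\Lambda=\bigoplus_{gG_m\in Q}\D_{G_m}\,g\ \subseteq\ \D .
\]
This is a $Q$-graded subring containing $kG$.

\begin{lemma}\label{lem_ore}
If $a\in\D$, then $a_q\in\Lambda$ for all $q\in Q$. For any finite set $A\subset\D$ there are nonzero $r,s\in\Lambda$ with $rA\subset\Lambda$ and $As\subset\Lambda$.
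\end{lemma}

\begin{proof}
The nonzero homogeneous elements of $\Lambda$ are units. So the geometric series shows, as above, that the series with all components in $\Lambda$ form a division ring. This proves the first assertion.

If $Q_0\le Q$ is finitely generated, then $Q_0$ is poly-$\mathbb Z$. The part of $\Lambda$ with degrees in $Q_0$ is therefore an iterated skew Laurent polynomial ring over a division ring, hence a noetherian domain. It follows that $\Lambda$ is a left and right Ore domain. Its ring of fractions is a division subring of $\D$ containing $kG$, so it equals $\D$. Now take common denominators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flat}]
Applying the involution to the first factor, we may let $G$ act on $\D\otimes\D$ by $g(a\otimes b)=ag^{-1}\otimes gb$. For $kG$-sub-bimodules $A,B\subseteq\D$, set
\[
C(A,B)=C_\bullet(G;N\otimes A\otimes B).
\]
These are subcomplexes of $C(\D,\D)$. Left multiplication on $A$ and right multiplication on $B$ commute with the $G$-action. They make $C(\D,\D)$ a complex of $\D$-bimodules.

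Let $z\in C(\D,\D)$ be a cycle of positive degree. By Lemma \ref{lem_union} we can choose $m$ with $z\in C(\D\cap L_m,\D)$. Form $Q$ and $\Lambda$ for this $m$. Grade $\Lambda\otimes\Lambda$ by giving $a_p\otimes b_{p'}$ the degree $pp'\in Q$. The $G$-action preserves this grading, so
\[
C(\Lambda,\Lambda)=\bigoplus_{q\in Q}C(\Lambda,\Lambda)_q .
\]
For each $q\in Q$ consider the map
\[
a\otimes b\longmapsto\sum_{pp'=q}a_p\otimes b_{p'}\qquad(a,b\in\D).
\]
The sum is finite because supports are well-ordered. The map is $G$-equivariant, and by Lemma \ref{lem_ore} it defines a chain map $e_q\colon C(\D,\D)\to C(\Lambda,\Lambda)_q$. On $C(\Lambda,\Lambda)$ this is the projection to the summand of degree $q$.

By the choice of $m$, the cycle $e_q(z)$ lies in $C(kG,\Lambda)$. The module $N\otimes kG\otimes\Lambda$ is free. Hence every $e_q(z)$ is a boundary in $C(\Lambda,\Lambda)$.

By Lemma \ref{lem_ore}, choose nonzero $r,s\in\Lambda$ with $rzs\in C(\Lambda,\Lambda)$. For each $q$,
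\[
e_q(rzs)=\sum_{pq'p'=q}r_p\,e_{q'}(z)\,s_{p'}
\]
is a finite sum of boundaries. Since $rzs$ is the sum of its finitely many nonzero components $e_q(rzs)$, it is a boundary. Multiplying by $r^{-1}$ and $s^{-1}$, we conclude that $z$ is a boundary.
\end{proof}

\section{Squares}\label{sec_squares}

In this section $G$ is an arbitrary group.

\begin{definition}\label{def_square}
A \emph{square} of a $kG$-module $M$ is a $kG$-module $T$ with a $kG$-linear involution $\tau$, together with a $kG$-linear map $M\otimes M\to T$, written $a\otimes b\mapsto a\cdot b$, such that
\begin{enumerate}[(a)]
\item $\tau(a\cdot b)=b\cdot a$;
\item the homomorphism $M\to\widehat H(T)$ given by $a\mapsto[a\cdot a]$ is bijective.
\end{enumerate}
We write $\varphi\colon\ker(1+\tau)\to M$ for the resulting surjection, whose kernel is $\im(1+\tau)$. The square is \emph{acyclic} if $H_i(G;T)=0$ for all $i>0$.
\end{definition}

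\begin{example}\label{ex_squares}
Choosing a basis shows that $M\otimes M$ is a square of $M$. Likewise $V\otimes M\otimes M$ is a square of $V\otimes M$. Here $\tau$ acts trivially on $V$, and $(v\otimes a)\cdot(w\otimes b)=vw\otimes a\otimes b$; condition (b) holds because $v^2=v$. If $G$ is RTFN and $M=\D$, both squares are acyclic by Theorem \ref{thm_flat}.
\end{example}

Let $T$ be a square of $M$, and let $\tau$ act on $C_\bullet(G;T)$ through the coefficients. If $c$ is a Tate cycle of degree $\le j$, then $(1+\tau)c_j=0$ and $\partial c_j=(1+\tau)c_{j-1}$. So $\varphi(c_j)\in C_j(G;M)$ is defined and is a cycle. We call it the \emph{symbol} of $c$ in degree $j$. The same terminology applies to chains on a space.

\begin{theorem}\label{thm_criterion}
Suppose $G$ is finite dimensional and $T$ is an acyclic square of $M$.
\begin{enumerate}
\item Let $c$ be a Tate cycle of degree $\le j$ in $C_\bullet(G;T)$. If the class of $c_0$ in $T_G$ lies in $(1+\tau)T_G$, then $\varphi(c_j)$ is a boundary.
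\item Let $F_j\subseteq\widehat H(T_G)$ consist of the classes $[c_0]$, where $c$ is a Tate cycle of degree $\le j$. Then $\bigcup_jF_j=\widehat H(T_G)$, and the symbol induces an isomorphism $F_j/F_{j-1}\cong H_j(G;M)$.
\end{enumerate}
\end{theorem}

The main step is to show that every cycle is a symbol. We do this geometrically, in a form which will be needed again in Section \ref{sec_fibers}.

Let $K$ be a finite simplicial complex with ordered vertices, and give $K\times K$ the standard product triangulation. The interchange $\tau$ is simplicial and preserves the vertex order of each simplex. So the only $\tau$-invariant simplices are those in the image of the diagonal $\Delta\colon K\to K\times K$. For a local system $M$ on $K$, let $\tau$ act on the simplicial chains $C_\bullet(K\times K;M\boxtimes M)$ by interchanging both the coordinates and the coefficients. If $z$ is a cycle on $K$, its shuffle product $z\times z$ is an invariant cycle, and hence a Tate cycle.

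\begin{lemma}[Diagonal]\label{lem_diagonal}
Suppose $\dim K\le j$ and $z\in C_j(K;M)$ is a cycle. Then there is a Tate cycle $c$ in $C_\bullet(K;M\otimes M)$ such that $\varphi(c_j)=z$ and $z\times z+\Delta_*c$ is a Tate boundary.
\end{lemma}

\begin{proof}
The cokernel of $\Delta_*$ is degreewise free over $k[\tau]$. By Lemma \ref{lem_tate}(1), $\Delta_*$ induces an isomorphism on $\widehat H$. So there is a Tate cycle $c$ with $[\Delta_*c]=[z\times z]$, and it has degree $\le j$. We compute its symbol on a given $j$-simplex $s$.

Let $M_s$ be the fiber of $M$ over $s$, let $a\in M_s$ be the coefficient of $s$ in $z$, and let $K'$ be $K$ with the interior of $s$ removed. Pass to chains relative to $K'$ and to $K'\times K\cup K\times K'$. The diagonal becomes a map
\[
M_s\otimes M_s\longrightarrow A(M_s):=C_\bullet(s\times s,\partial(s\times s);k)\otimes M_s\otimes M_s ,
\]
with source in degree $j$. Its cokernel is again free. It therefore induces an isomorphism $M_s\cong\widehat H(A(M_s))$, natural in the vector space $M_s$. This isomorphism sends the coefficient of $s$ in $\varphi(c_j)$ to the class of $(s\times s)\otimes a\otimes a$. We must show that it sends $a$ to the same class.

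By naturality with respect to the map $k\to M_s$, $1\mapsto a$, we may assume that $M_s=k$ and $a=1$. Then $\widehat H(A(k))\cong k$, and it is enough to see that $[s\times s]\neq0$. The inclusion of the line spanned by $s\times s$ in $A(k)$ is an equivariant quasi-isomorphism of bounded complexes. By Lemma \ref{lem_tate}(2) it is an isomorphism on $\widehat H$, as required.
\end{proof}

\begin{corollary}\label{cor_lift}
Let $T$ be a square of $M$. Every cycle $z\in C_j(G;M)$ is the symbol of a Tate cycle of degree $\le j$ in $C_\bullet(G;T)$.
\end{corollary}

\begin{proof}
The class of $z$ is carried by a map $K\to BG$, where $K$ is a finite simplicial complex of dimension $\le j$. Apply Lemma \ref{lem_diagonal}, and push forward along $K\to BG$ and $M\otimes M\to T$. We obtain a Tate cycle with symbol $z+\partial w$ for some $w\in C_{j+1}(G;M)$. Choose an invariant chain $\tilde w\in C_{j+1}(G;T)$ with $\varphi(\tilde w)=w$, and add $d\tilde w=\partial\tilde w$.
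\end{proof}

\begin{lemma}\label{lem_boundary}
If a Tate boundary $c$ in $C_\bullet(G;T)$ has degree $\le j$, then $\varphi(c_j)$ is a boundary.
\end{lemma}

\begin{proof}
Write $c=db$, and suppose the highest component of $b$ is $b_m$ with $m>j+1$. Since $c_m=c_{m-1}=0$, the chain $b_m$ is invariant and $\varphi(b_m)$ is a cycle. By Corollary \ref{cor_lift}, we may add a Tate cycle of degree $\le m$ to $b$ so as to achieve $\varphi(b_m)=0$. Then $b_m=(1+\tau)e$ for some $e$, and $b+de$ has degree $\le m-1$. Neither step changes $db$.

We may thus assume that $b$ has degree $\le j+1$. Then $b_{j+1}$ is invariant and $c_j=\partial b_{j+1}+(1+\tau)b_j$. Hence $\varphi(c_j)=\partial\varphi(b_{j+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_criterion}]
We first show that the surjection $C_\bullet(G;T)\to T_G$ induces an isomorphism on $\widehat H$. Its kernel $C'$ is acyclic. Given a Tate cycle in $C'$, apply the procedure from the proof of Lemma \ref{lem_tate}(2). Once we have passed its highest component, each step replaces a homogeneous cycle $\partial b$ by $(1+\tau)b$. Our Tate cycle is therefore homologous to an ordinary cycle in $C_m(G;\im(1+\tau))$, with $m$ as large as we please. As $G$ is finite dimensional, this cycle equals $\partial e$ for some $e\in C_{m+1}(G;\im(1+\tau))$. But $\partial e=de$. Hence $\widehat H(C')=0$.

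(1). The hypothesis now says that $c$ is a Tate boundary. Apply Lemma \ref{lem_boundary}.

(2). The filtration is exhaustive by the first paragraph. The symbol map $F_j\to H_j(G;M)$ is well defined by (1), it is onto by Corollary \ref{cor_lift}, and it vanishes on $F_{j-1}$. Suppose $\varphi(c_j)=\partial w$. After adding $d\tilde w$ as in Corollary \ref{cor_lift}, we have $\varphi(c_j)=0$. Then $c_j=(1+\tau)e$ for some $e$, and $c+de$ has degree $\le j-1$. So the kernel is $F_{j-1}$.
\end{proof}

\section{Poincar\'e Duality}\label{sec_duality}

Theorems \ref{thm_vanishing} and \ref{thm_anisotropy} follow from a statement about cap products on an arbitrary pair.

\begin{proposition}\label{prop_cap}
Let $G$ be a finite dimensional group and $T$ an acyclic square of $M$. Let $(X,Y)$ be a pair of spaces and $f\colon X\to BG$ a map. Suppose $\eta\in H_n(X,Y;k)$ and $y\in H^{n-j}(X,Y;M)$. Then $f_*(\eta\cap y)=0$ in $H_j(G;M)$ in each of the following cases.
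\begin{enumerate}
\item $2j>n$.
\item $2j=n$, and $f_*(\eta\cap(y\cup y))\in T_G$ lies in $(1+\tau)T_G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $p=n-j$; we may assume $p\ge0$. Represent $\eta$ by a relative singular cycle and $y$ by a relative cocycle. Steenrod's cup-$i$ products \cite{Steenrod}, followed by $M\otimes M\to T$, give cochains
\[
u_i=y\cup_iy\in C^{2p-i}(X,Y;T),\qquad 0\le i\le p.
\]
With the convention $u_{-1}=0$, they satisfy
\[
\delta u_i=(1+\tau)u_{i-1},\qquad u_0=y\cup y,\qquad u_p(s)=y(s)\cdot y(s)
\]
for every $p$-simplex $s$. These products are given by natural formulas in the faces of a simplex, so they apply to pairs and to local coefficients (cf.\ the proof of \cite[prop.~4.4]{Choi}).

Since $u_i$ vanishes on $Y$, we have $\partial(\eta\cap u_i)=\eta\cap\delta u_i$. Also $(1+\tau)u_p=0$. Therefore
\[
c=\sum_{i=0}^pf_*(\eta\cap u_i)
\]
is a Tate cycle in $C_\bullet(G;T)$. Its components lie in degrees $2j-n,\dots,j$, and its symbol is $f_*(\eta\cap y)$. In case (1) we have $c_0=0$. In case (2) we have $c_0=f_*(\eta\cap(y\cup y))$. Theorem \ref{thm_criterion}(1) applies in both cases.
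\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vanishing}]
By \eqref{eq_duality}, every class in $H_j(X;\D)$ has the form $[X]\cap y$. Apply Proposition \ref{prop_cap}(1) to the acyclic square $\D\otimes\D$ of $\D$.
\end{proof}

Now let $n=2j$. For $x=[X]\cap y$ and $x'=[X]\cap y'$ in $H_j(X;\D)$, the intersection form is
\[
\lambda(x,x')=f_*\bigl([X]\cap(y\cup y')\bigr)\in(\D\otimes\D)_G\cong\D .
\]

\begin{proof}[Proof of Theorem \ref{thm_anisotropy}]
The isomorphism \eqref{eq_coinvariants} takes $(1+\tau)(\D\otimes\D)_G$ to $\Alt(\D)$. So if $\lambda(x,x)\in\Alt(\D)$, Proposition \ref{prop_cap}(2) gives $f_*x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_symmetric}]
Take $T=\D\otimes\D$ in Theorem \ref{thm_criterion}(2). By \eqref{eq_coinvariants}, $\widehat H(T_G)=\Sym(\D)/\Alt(\D)$. For $a\in\D$, the endomorphism $b\otimes b'\mapsto ba\otimes b'a$ of $T$ commutes with $G$ and with $\tau$. It acts on $T_G=\D$ by $s\mapsto\bar asa$, and on symbols by right multiplication by $a$. Hence the $F_j$ are $\D$-subspaces, and the isomorphisms $F_j/F_{j-1}\cong H_j(G;\D)$ are $\D$-linear. The filtration is finite because $G$ is finite dimensional.
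\end{proof}

\section{Coarse Embeddings}\label{sec_coarse}

In this section we prove Theorem \ref{thm_coarse} by transporting $\D$ and its square to the fundamental group of $X$. A function $\alpha\colon G\to\pi$ between groups is a \emph{coarse embedding} if, for every $S\subseteq G\times G$,
\[
\{g^{-1}g':(g,g')\in S\}\text{ is finite}\iff\{\alpha(g)^{-1}\alpha(g'):(g,g')\in S\}\text{ is finite}.
\]
For finitely generated groups this is the usual notion for the word metrics.

\begin{proposition}\label{prop_induce}
Let $\alpha\colon G\to\pi$ be a coarse embedding. There is a functor $I$ from $kG$-modules to $k\pi$-modules such that, for every $M$,
\begin{enumerate}
\item $H_*(\pi;I(M))\cong H_*(G;V\otimes M)$;
\item $I(M\otimes M)$ is a square of $I(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\R$ be the space of functions $u\colon\pi\times G\to k$ for which the set
\[
\{\alpha(g)^{-1}p: u(p,g)\neq0\}
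\]
is finite. For fixed $h\in G$, the elements $\alpha(g)^{-1}\alpha(gh)$ form a finite set. So $\pi\times G$ acts on $\R$ by right translation. Define $I(M)=(\R\otimes M)_G$.

The space $\R$ is the direct sum, over $q\in\pi$, of the spaces of functions supported on $\{(\alpha(g)q,g):g\in G\}$. The group $\pi$ permutes these summands freely. Hence $\R$ is a free $k\pi$-module. Summation over $p$ identifies $\R_\pi$ with the functions on $G$ under right translation, and inversion identifies this module with $V$.

Next let $B\subset\pi$ be finite, and let $\R_B\subseteq\R$ consist of the functions supported on $\alpha(G)B\times G$. Choose $\beta\colon\alpha(G)B\to G$ with $p\in\alpha(\beta(p))B$. As $\alpha$ is a coarse embedding, a function $u$ on $\alpha(G)B\times G$ lies in $\R_B$ if and only if
\[
\{\beta(p)^{-1}g:u(p,g)\neq0\}
\]
is finite. As before, it follows that $\R_B\cong k^{\alpha(G)B}\otimes kG$ is a free $kG$-module. Since $\R$ is the directed union of the $\R_B$, it is flat over $kG$. Thus $I$ is exact, and both Hochschild--Serre spectral sequences for $\pi\times G$ collapse. They give
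\[
H_*(\pi;I(M))\cong H_*(\pi\times G;\R\otimes M)\cong H_*(G;V\otimes M),
\]
which proves (1).

For (2), send $u\otimes a\in\R\otimes M$ to the function $p\mapsto\sum_gu(p,g)\,ga$ on $\pi$. The sum is finite, and we obtain a natural $\pi$-equivariant map from $I(M)$ to the $M$-valued functions on $\pi$. By the above description of $\R_B$, it identifies $(\R_B\otimes M)_G$ with the functions $\Phi\colon\alpha(G)B\to M$ for which $\beta(p)^{-1}\Phi(p)$ takes finitely many values. This condition is preserved by pointwise tensor products. Passing to the union over $B$, we get a map
\[
I(M)\otimes I(M)\longrightarrow I(M\otimes M)
\]
satisfying condition (a) of Definition \ref{def_square}. Since $I$ is exact, $I(\varphi)$ identifies $\widehat H(I(M\otimes M))$ with $I(M)$. It is computed pointwise, so it sends $[\Phi\cdot\Phi]$ to $\Phi$. This is condition (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_coarse}]
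(1). Put $\pi=\pi_1(X)$, so that $X\simeq B\pi$. By \eqref{eq_duality}, $\pi$ is finite dimensional. By Proposition \ref{prop_induce} and Theorem \ref{thm_flat}, $I(\D\otimes\D)$ is an acyclic square of $I(\D)$. Now \eqref{eq_duality} and Proposition \ref{prop_cap}(1), applied to the group $\pi$, show that
\[
H_j(G;V\otimes\D)\cong H_j(\pi;I(\D))=0 .
\]
By Lemma \ref{lem_split}, $H_j(G;\D)=0$.

(2). Apply (1) and \eqref{eq_compare} to a suitable subgroup of finite index. The result follows because $L^2$-Betti numbers are multiplicative in the index \cite{Luck}.
\end{proof}

\section{Large Fibers}\label{sec_fibers}

We turn to Theorem \ref{thm_fibers}. The role of the fundamental class will be played by the equivariant class of the diagonal in $W\times W$ (cf.\ \cite{Haefliger}). We write $H^*_\tau$ for Borel cohomology with coefficients in $k$, so that $H^*_\tau(\mathrm{pt})=k[t]$.

\begin{lemma}\label{lem_thom}
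Let $W$ be an $n$-manifold without boundary. There is a class
\[
\theta\in H^n_\tau(W\times W,\,W\times W\setminus\Delta)
\]
whose restriction to each point of the diagonal is $t^n$.
\end{lemma}

\begin{proof}
We may assume that $W$ is connected. By the Thom isomorphism for the tangent microbundle, the ordinary cohomology of the pair vanishes below degree $n$ and is $k$ in degree $n$. The Borel spectral sequence shows that the Thom class has a unique equivariant lift $\theta$. By uniqueness, the restriction of $\theta$ to a chart $\mathbb R^n\times\mathbb R^n$ is the pullback under $(x,y)\mapsto x-y$ of the Thom class of $n$ copies of the sign representation. The Euler class of that representation is $t^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fibers}]
Let $n=\dim W<2j$. Attaching an open collar, we may assume that $W$ has no boundary. Suppose that all fibers of $f$ have diameter at most $R$.

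Passing to a subgroup of finite index, we may assume that $G$ is RTFN. Then $G$ is torsion-free, so it acts freely on $E$ and is finite dimensional. After subdivision, $E/G$ is a finite simplicial complex. Let $K$ be its $j$-skeleton, with ordered vertices, and let $\tilde K\subseteq E$ be the preimage. By \eqref{eq_compare} there is a cycle $z\in C_j(K;\D)$ whose class in $H_j(G;\D)$ is nonzero. We shall show that $1\otimes z$ represents zero in $H_j(G;V\otimes\D)$, contradicting Lemma \ref{lem_split}.

\medskip
\noindent\emph{Step 1: a cocycle near the diagonal.}
Let $Z=\tilde K\times\tilde K$, with the diagonal action of $G$. Let $F\subseteq Z$ be the union of the products $s\times s'$ of closed simplices with $\operatorname{dist}(s,s')>R$. This subcomplex is invariant under $G$ and $\tau$. Only finitely many $G$-orbits of simplices of $Z$ lie outside it.

The map $f\times f$ sends $F$ into $W\times W\setminus\Delta$. Represent $(f\times f)^*\theta\in H^n_\tau(Z,F)$ by a cocycle of the Borel double complex. This is a sum
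\[
u=u^0+\dots+u^n,\qquad u^m\in C^m(Z,F;k),\qquad(\delta+1+\tau)u=0 .
\]
By Lemma \ref{lem_thom}, $u^0(v,v)=1$ for every vertex $v$ of $\tilde K$.

The cochain $u$ need not be $G$-invariant, so we record all its translates at once. For a simplex $s$ of $Z$, define $U(s)\in V$ by
\[
U(s)(g)=u(g^{-1}s).
\]
Then $U=U^0+\dots+U^n$ is a $G$-equivariant $V$-valued cochain. It vanishes on $F$ and satisfies $(\delta+1+\tau)U=0$. Moreover $U^0(v,v)$ is the constant function $1$.

\medskip
\noindent\emph{Step 2: capping with $U$.}
Put $T=V\otimes\D\otimes\D$. A chain $b\in C_m(K\times K;\D\boxtimes\D)$ is the same thing as a $(G\times G)$-invariant locally finite chain on $Z$ with coefficients in $\D\otimes\D$. Form its Alexander--Whitney cap product with $U$. The result is $G$-invariant, and only simplices outside $F$ contribute to it. We may therefore regard it as a finite chain
\[
b\cap U\in\bigoplus_i\bigl(C_i(Z;k)\otimes T\bigr)_G .
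\]
Since $\tau$ preserves the vertex orders, $\tau(b\cap U)=\tau b\cap\tau U$.

For $b=\sum b_m$ and $\epsilon\in\mathbb Z/2$, set
\[
\Psi_\epsilon(b)=\sum_mb_m\cap\tau^{m+\epsilon}U .
\]
With $e=m+\epsilon$ we have
\begin{align*}
\partial(b_m\cap\tau^eU)&=\partial b_m\cap\tau^eU+b_m\cap\tau^e\delta U,\\
(1+\tau)(b_m\cap\tau^eU)&=(1+\tau)b_m\cap\tau^{e+1}U+b_m\cap\tau^e(1+\tau)U .
\end{align*}
When these equations are added, their last terms cancel. Hence
\begin{equation}\label{eq_chainmap}
d\,\Psi_\epsilon(b)=\Psi_{\epsilon+1}(db).
\end{equation}

As $G$ is torsion-free, it acts freely on unordered pairs of vertices of $\tilde K$. So there is a $G$-equivariant function $\mu$ from the vertices of $Z$ to $G$ with $\mu\tau=\mu$. Applying $\mu$ to the vertices of each simplex gives a chain map
\[
\mu_*\colon\bigl(C_\bullet(Z;k)\otimes T\bigr)_G\longrightarrow C_\bullet(G;T)
\]
which commutes with $\tau$. Its restriction to the diagonal represents the classifying map $K\to BG$.

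\medskip
\noindent\emph{Step 3: two representatives of one class.}
Let $c$ be the Tate cycle associated with $z$ by Lemma \ref{lem_diagonal}. By \eqref{eq_chainmap},
\[
c'=\mu_*\Psi_0(z\times z)\qquad\text{and}\qquad c''=\mu_*\Psi_0(\Delta_*c)
\]
are homologous Tate cycles in $C_\bullet(G;T)$.

The components of $c'$ lie in degrees at least $2j-n>0$. So the class of $c''_0$ lies in $(1+\tau)T_G$. On the other hand, $c''$ has degree $\le j$. Only $c_j$ and $U^0$ contribute to $c''_j$, and $U^0=1$ on the diagonal. Hence the symbol of $c''$ is the image of $1\otimes z$ in $C_j(G;V\otimes\D)$.

By Example \ref{ex_squares}, $T$ is an acyclic square of $V\otimes\D$. Theorem \ref{thm_criterion}(1) now shows that this symbol is a boundary. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_action}]
Suppose $G$ acts properly discontinuously on a contractible manifold $W$. Passing to a subgroup of finite index, we may assume that $G$ acts freely and cocompactly on a contractible simplicial complex $E$. There is an equivariant map $f\colon E\to W$. Choose a compact set $A\subseteq E$ with $GA=E$. If $f(gx)=f(g'x')$ with $x,x'\in A$, then $g^{-1}g'f(A)$ meets $f(A)$. So $g^{-1}g'$ lies in a fixed finite set. The fibers of $f$ are therefore uniformly bounded, and Theorem \ref{thm_fibers} gives $\dim W\ge2j$.

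For the last assertion, thicken the classifying space to a compact $2j$-manifold as in Remark \ref{rem_sharp}, and take the universal cover of its interior.
\end{proof}

\section{Historical Remarks}\label{sec_history}

The closest predecessor of this paper is \cite{Choi}. The idea of applying cup-$i$ products to a module whose tensor square is acyclic is due to Choi, and the cochains $u_i$ in Proposition \ref{prop_cap} are his. He works in the lowest degree in which cohomology is nonzero, which suffices for a closed aspherical complex. For a map $X\to BG$, or for the coefficients $V\otimes\D$, one has to treat a single class in the presence of homology in other degrees. This is the purpose of Lemma \ref{lem_boundary}. Choi proves his Tor theorem using actions on trees. The proof of Theorem \ref{thm_flat} is different; it uses the description of $\D$ by series over nilpotent quotients, which goes back to Eizenbud and Lichtman \cite{EL}.

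Lemma \ref{lem_diagonal} is a version with local coefficients of the classical relation between Smith theory and Steenrod squares. The use of the equivariant diagonal class to detect double points is due to van Kampen, Wu and Haefliger; see \cite{Haefliger}. Theorem \ref{thm_anisotropy} is analogous to the theorem of Papadakis and Petrotou \cite{PP} on face rings of spheres in characteristic $2$.

Bestvina, Kapovich and Kleiner \cite{BKK} bounded action dimensions from below by finding van Kampen obstructors at infinity. The action dimension conjecture was verified for right-angled Artin groups in \cite{ADOS}, by an analysis of such obstructors. Okun and Schreve \cite{OS} related the conjecture to the Singer conjecture through the reflection group trick, and proved it for several classes of groups. In Theorem \ref{thm_fibers} no obstructor has to be found: the obstruction is produced by the $L^2$-homology class itself. Finally, induction along a coarse embedding was introduced by Shalom \cite{Shalom}, and Proposition \ref{prop_induce}(1) is a variant of the constructions in \cite{Shalom} and \cite{Li}.

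\begin{thebibliography}{ADOS}

\bibitem[Ag]{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[ADOS]{ADOS} G.~Avramidi, M.~W. Davis, B.~Okun and K.~Schreve, \emph{The action dimension of right-angled Artin groups}, Bull. Lond. Math. Soc. \textbf{48} (2016), 115--126.

\bibitem[AOS1]{AOS21} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. \textbf{226} (2021), 711--723.

\bibitem[AOS2]{AOS} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Homology growth, hyperbolization, and fibering}, Geom. Funct. Anal. \textbf{34} (2024), 303--376.

\bibitem[BKK]{BKK} M.~Bestvina, M.~Kapovich and B.~Kleiner, \emph{Van Kampen's embedding obstruction for discrete groups}, Invent. Math. \textbf{150} (2002), 219--235.

\bibitem[Ch]{Choi} S.~Choi, \emph{Singer vanishing and Gal's conjecture}, arXiv:2612.19833 (2026).

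\bibitem[DO]{DO} M.~W. Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. \textbf{5} (2001), 7--74.

\bibitem[DK]{DK} G.~Duchamp and D.~Krob, \emph{The lower central series of the free partially commutative group}, Semigroup Forum \textbf{45} (1992), 385--394.

\bibitem[EL]{EL} A.~Eizenbud and A.~I. Lichtman, \emph{On embedding of group rings of residually torsion free nilpotent groups into skew fields}, Trans. Amer. Math. Soc. \textbf{299} (1987), 373--386.

\bibitem[Ha]{Haefliger} A.~Haefliger, \emph{Points multiples d'une application et produit cyclique r\'eduit}, Amer. J. Math. \textbf{83} (1961), 57--70.

\bibitem[HW1]{HW1} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[HW2]{HW2} F.~Haglund and D.~T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010), 1890--1903.

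\bibitem[Hu]{Hughes} I.~Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. \textbf{23} (1970), 181--188.

\bibitem[KQS]{KQS} J.~R. Klein, L.~Qin and Y.~Su, \emph{On the various notions of Poincar\'e duality pair}, Trans. Amer. Math. Soc. \textbf{375} (2022), 4251--4283.

\bibitem[Li]{Li} X.~Li, \emph{Dynamic characterizations of quasi-isometry and applications to cohomology}, Algebr. Geom. Topol. \textbf{18} (2018), 3477--3535.

\bibitem[L\"u]{Luck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, Berlin, 2002.

\bibitem[Ne]{Neumann} B.~H. Neumann, \emph{On ordered division rings}, Trans. Amer. Math. Soc. \textbf{66} (1949), 202--252.

\bibitem[OS]{OS} B.~Okun and K.~Schreve, \emph{The $L^2$-(co)homology of groups with hierarchies}, Algebr. Geom. Topol. \textbf{16} (2016), 2549--2569.

\bibitem[PP]{PP} S.~A. Papadakis and V.~Petrotou, \emph{The characteristic 2 anisotropicity of simplicial spheres}, arXiv:2012.09815 (2020).

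\bibitem[Sh]{Shalom} Y.~Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. \textbf{192} (2004), 119--185.

\bibitem[St]{Steenrod} N.~E. Steenrod, \emph{Products of cocycles and extensions of mappings}, Ann. of Math. (2) \textbf{48} (1947), 290--320.

\bibitem[Wa]{Wall} C.~T.~C. Wall, \emph{Poincar\'e complexes: I}, Ann. of Math. (2) \textbf{86} (1967), 213--245.

\end{thebibliography}

\end{document}
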